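\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lim}{\operatorname{Lim}}

\begin{document}
\title[The exact LIL constant in Banach space]{The exact constant in the LIL for L\'evy processes and random walks in Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the almost sure upper limit of $\|X_t\|/b(t)$ for L\'evy processes as $t\downarrow0$, and for random walks as $t\to\infty$, in an arbitrary separable Banach space. It is given by an integral test for the least energy with which a typical path can be steered out of a ball by non-anticipating shifts. This identifies the constant in the bounded law of the iterated logarithm, a question left open by Ledoux and Talagrand. For compact covariances we obtain closed formulas. The same test describes the cluster set.
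\end{abstract}
\maketitle

\section{Introduction}
Let $\{X_t:t\ge0\}$ be a L\'evy process with c\`adl\`ag paths in a real separable Banach space $(B,\|\cdot\|)$, starting at $0$. Denote by $\Sigma$ the covariance form of its Gaussian part and by $\Pi$ its L\'evy measure, and put $\overline\Pi(x)=\Pi\{y:\|y\|>x\}$. Given a norming function $b$, we want to compute the almost surely constant quantity $\limsup_{t\downarrow0}\|X_t\|/b(t)$.

For $B=\R$ the subject goes back to Khintchine, who showed that only the Gaussian part contributes when $b(t)=\sqrt{2t\log\log1/t}$ (see \cite[Section 47]{Sato}). Bertoin, Doney and Maller \cite{BDM} found the constant for $b(t)=\sqrt t$, and Savov \cite{Sav} extended their test to a class of norming functions. Einmahl \cite{E} treated purely non-Gaussian processes in $\R^d$. For regular $b$ with $\int_0^1\overline\Pi(b(t))dt<\infty$ he proved that the upper limit equals
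\begin{equation}\label{alpha}
\alpha_0=\sup\Big\{\alpha\ge0:\int_0^1\exp\Big(-\frac{\alpha^2b^2(t)}{2tV(b(t))}\Big)\frac{dt}t=\infty\Big\},
\end{equation}
where $V(x)=\sup_{|z|\le1}\int_{|y|\le x}\langle y,z\rangle^2\Pi(dy)$. He also described the cluster sets and suggested that the method should carry over to infinite dimensions.

In that theory $X_t/b(t)$ tends to zero in probability whenever the upper limit is finite, so the constant is produced by rare fluctuations alone. In infinite dimensions the \emph{typical} size of $\|X_t\|$ can be of order $b(t)$ as well. How the two effects combine has been unknown even in the classical setting, which we now recall.

Let $Z,Z_1,Z_2,\dots$ be i.i.d.\ in $B$ and $S_n=Z_1+\dots+Z_n$. Write $Lx=\log(x\vee e)$, $LLx=L(Lx)$, $a_n=\sqrt{2nLLn}$ and
$$\Lambda=\limsup_{n\to\infty}\frac{\|S_n\|}{a_n},\qquad \sigma^2=\sup_{f\in B_1^*}\E f(Z)^2,\qquad \Gamma=\limsup_{n\to\infty}\frac{\E\|S_n\|}{a_n},$$
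where $B_1^*$ is the unit ball of the dual space $B^*$. Ledoux and Talagrand \cite{LT88} proved that $\Lambda<\infty$ if and only if
\begin{equation}\label{BLIL}
\E\frac{\|Z\|^2}{LL\|Z\|}<\infty,\quad \E Z=0,\quad \sigma<\infty,\quad S_n/a_n\text{ is bounded in probability}.
\end{equation}
If moreover $S_n/a_n\to0$ in probability, then $\Lambda=\sigma$ (see \cite{AKL,LT90}). To find $\Lambda$ without this assumption is Problem 5 on p.~457 of \cite{LT}. The best general result we know of is the estimate
\begin{equation}\label{EL}
\max(\sigma,\Gamma)\le\Lambda\le\sigma+\Gamma
\end{equation}
of Einmahl and Li \cite{EL}, who have a version for general norming sequences too. Alexander \cite{Al} characterized the cluster set of $S_n/a_n$, but this set can be empty and does not determine $\Lambda$.

Of course the Borel--Cantelli lemma expresses $\Lambda$ through the tail probabilities $\PP\{\|S_n\|>\lambda a_n\}$. The task is to express it through the data in \eqref{BLIL}, that is, the covariance and the typical behavior of the sums. We do this for every $Z$ satisfying \eqref{BLIL}. The answer is a special case of a formula for general norming functions which also holds for L\'evy processes at zero and reduces to \eqref{alpha} in $\R^d$. In full generality it is variational. It takes a closed form when the covariance is compact, and an example shows why that form fails otherwise.

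\section{Statement of Main Results}
We handle two situations together.
\begin{itemize}
\item[(I)] $X$ is a L\'evy process in $B$, $\T=\,]0,1]$ and $t_*=0$.
\item[(II)] $X_t=S_t$ is a random walk in $B$, $\T=\{1,2,\dots\}$ and $t_*=\infty$. Here $\Pi$ is the law of $Z$, jumps are steps, and $\int_\T\cdots dt$ is a sum.
\end{itemize}
The words ``eventually'' and ``infinitely often'' (i.o.) refer to $t\to t_*$, and $\mathcal F_s=\sigma(X_u:u\le s)$. Throughout, $b:\,]0,\infty[\,\to\,]0,\infty[$ is continuous and satisfies
\begin{gather}
b(t)/t^\rho\text{ is non-decreasing for some }\rho>0,\label{b1}\\
\lim_{a\downarrow1}\limsup_{t\to t_*}b(at)/b(t)=1.\label{b2}
\end{gather}
Up to a change away from $t_*$, this covers the norming functions of \cite{E} and \cite{EL}. Two conditions are necessary for a finite upper limit:
\begin{gather}
\int_\T\overline\Pi(b(t))\,dt<\infty,\label{H1}\\
\lim_{M\to\infty}\limsup_{t\to t_*}\PP\{\|X_t\|>Mb(t)\}=0.\label{H2}
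\end{gather}

Let $X^{(t)}$ be the process obtained from $X$ by deleting all jumps of norm greater than $b(t)$. For $f\in B^*$ and $x\in B$ set
$$\Sigma_t(f)=\operatorname{Var}f(X_1^{(t)}),\qquad |x|_t=\sup\{f(x):\Sigma_t(f)\le1\},\qquad\sigma_t^2=\sup_{f\in B_1^*}\Sigma_t(f).$$
In case (I), $\Sigma_t(f)=\Sigma(f)+\int_{\|y\|\le b(t)}f(y)^2\Pi(dy)$. The ellipsoid $K_t=\{x:|x|_t\le1\}$ has support function $\Sigma_t^{1/2}$, so $\sup_{x\in K_t}\|x\|=\sigma_t$.

A \emph{control} on $[0,t]$ consists of times $0=t_0<\dots<t_m=t$ and $B$-valued random vectors $h_1,\dots,h_m$, where $h_j$ is $\mathcal F_{t_{j-1}}$-measurable. The $t_j$ are rational multiples of $t$ in case (I) and integers in case (II). The total shift and the \emph{energy} of the control are
$$h=\sum_{j=1}^mh_j,\qquad\sum_{j=1}^m\frac{|h_j|_t^2}{2(t_j-t_{j-1})}.$$
Bounds on the energy are always meant almost surely. By the Cauchy--Schwarz inequality,
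\begin{equation}\label{CS}
h\in\sqrt{2tr}\,K_t\quad\text{if the energy is at most }r.
\end{equation}
Fix $\beta\in\,]0,1[$, for instance $\beta=1/2$. For a Borel set $A\subset B$ let $R_t(A)$ be the infimum of all $r\ge0$ for which some control of energy at most $r$ satisfies
$$\PP\{(X_t+h)/b(t)\in A\}\ge\beta,$$
with $\inf\emptyset=\infty$. Put $R_t(\lambda)=R_t(\{x:\|x\|\ge\lambda\})$. This definition involves only the truncated covariance and events of probability at least $\beta$. Integrals containing $R_t$ may be read as upper integrals.

\begin{theo}\label{main}
If \eqref{H1} or \eqref{H2} fails, then $\limsup_{t\to t_*}\|X_t\|/b(t)=\infty$ almost surely. If both hold, then for every choice of $\beta$ we have with probability one
$$\limsup_{t\to t_*}\frac{\|X_t\|}{b(t)}=\sup\Big\{\lambda\ge0:\int_\T e^{-R_t(\lambda)}\frac{dt}t=\infty\Big\}.$$
\end{theo}

For the classical norming $b(n)=a_n$ the formula can be written with expectations. Let
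$$v_n(\theta)=\sup\big\{\E\|S_n+h\|/a_n:\text{the control has energy at most }\theta LLn\big\}.$$
For $0\le\theta<1$ and a bounded sequence $(y_n)$ define
$$\Lim_\theta y_n=\inf\Big\{\lambda:\sum_{n:\,y_n>\lambda}\frac1{n(Ln)^\theta}<\infty\Big\}.$$
This is an upper limit which ignores sparse sets of indices. It equals $\lim y_n$ when the limit exists, and it commutes with finite maxima and with continuous increasing maps.

\begin{theo}\label{classical}
Assume \eqref{BLIL}. Then with probability one
$$\Lambda=\sup_{0\le\theta<1}\Lim_\theta v_n(\theta).$$
If only controls with at most $m$ intervals are admitted, the right-hand side decreases by at most $\sigma\sqrt{2/m}$.
\end{theo}

Thus a bounded number of decisions gives $\Lambda$ to any prescribed accuracy. Estimate \eqref{EL} corresponds to the trivial bounds on $v_n(\theta)$.

Next write $\|f\|_2=(\E f(Z)^2)^{1/2}$ and let
$$K=\{x\in B:f(x)\le\|f\|_2\text{ for all }f\in B^*\}.$$
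This is the image of the unit ball of $L^2$ under the bounded operator $g\mapsto\E(gZ)$, and it is compact whenever $\E\|Z\|^2<\infty$ (see \cite[Section 8.2]{LT}). For $f\in B_1^*$ put $U(f,\epsilon)=\{g\in B_1^*:\|g-f\|_2<\epsilon\}$ and
$$\Gamma_\theta(f)=\lim_{\epsilon\downarrow0}\,\Lim_\theta\,\E\sup_{g\in U(f,\epsilon)}g(S_n)/a_n .$$

\begin{theo}\label{compact}
Assume \eqref{BLIL} and let $K$ be compact. Then
$$\Lambda=\sup_{0\le\theta<1}\Lim_\theta\,\sup_{x\in K}\E\Big\|\frac{S_n}{a_n}+\sqrt\theta\,x\Big\|
=\sup_{0\le\theta<1}\,\sup_{f\in B_1^*}\big\{\sqrt\theta\,\|f\|_2+\Gamma_\theta(f)\big\}.$$
\end{theo}

So the two terms of the upper bound in \eqref{EL} do add up, but only locally on the dual ball.

\begin{cor}\label{lp}
Assume \eqref{BLIL} in $B=\ell_p$, $1\le p<2$, and let $\Gamma_\theta=\Lim_\theta\E\|S_n\|/a_n$. Then
$$\Lambda^p=\sup_{0\le\theta<1}\big(\theta^{p/2}\sigma^p+\Gamma_\theta^p\big).$$
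If $Z$ is symmetric, then $\Lambda^p=\sigma^p+\Gamma^p$.
\end{cor}

Without compactness the shifts have to depend on the path.

\begin{exa}\label{ex}
There is a symmetric $Z$ in $c_0$ satisfying \eqref{BLIL} for which
$$\limsup_{n\to\infty}\,\sup_{x\in K}\E\|S_n/a_n+x\|\le1\qquad\text{and}\qquad\Lambda\ge\sqrt2.$$
\end{exa}

All of this rests on a result for arbitrary sets, which also deals with the cluster set. For $A\subset B$ and $\epsilon>0$ define the open set
$$A^\epsilon=\{y:\|y-x\|<\epsilon(1+\|x\|)\text{ for some }x\in A\}.$$
Note that $(A^\epsilon)^\eta\subset A^{\epsilon+\eta+\epsilon\eta}$.

\begin{theo}\label{sets}
Assume \eqref{H1} and \eqref{H2}, and let $A\subset B$. If
\begin{equation}\label{test}
\int_\T e^{-R_t(A^\epsilon)}\frac{dt}t=\infty\quad\text{for all }\epsilon>0,
\end{equation}
then almost surely $X_t/b(t)\in A^\epsilon$ i.o.\ for all $\epsilon>0$. Otherwise there is an $\epsilon>0$ such that almost surely $X_t/b(t)\notin A^\epsilon$ eventually. In particular, a point $x$ belongs almost surely to the cluster set of $X_t/b(t)$ if and only if \eqref{test} holds for $A=\{x\}$.
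\end{theo}

The next corollary is the direct extension of \cite[Theorem 2.3]{E} to Banach space. Its formula for the upper limit is, for random walks, essentially that of \cite{EL}.

\begin{cor}\label{zero}
Assume \eqref{H1} and that $X_t/b(t)\to0$ in probability. Then $R_t(A^\epsilon)$ in \eqref{test} can be replaced by $b^2(t)\inf_{x\in A^\epsilon}|x|_t^2/(2t)$, and $R_t(\lambda)$ in Theorem \ref{main} by $\lambda^2b^2(t)/(2t\sigma_t^2)$.
\end{cor}

Theorem \ref{sets} is proved in Section 3. The main step is Theorem \ref{MD}, a two-sided moderate deviation estimate for arbitrary Borel sets. Unlike the usual moderate deviation principle in Banach space \cite{Le}, it does not require the normalized sums to be small in probability. For Brownian motion, the representation of rare events by adapted drifts goes back to F\"ollmer and to Bou\'e and Dupuis \cite{BD}; see also \cite{Leh}. We use Marton's step-by-step coupling \cite{Ma}, and we split densities according to their distance from $1$ as in \cite{BDG}. The additional point is Lemma \ref{thin}, which shows that a small adapted change of measure acts like a shift, whatever the geometry of $B$. Section 4 contains the proofs of Theorems \ref{main} and \ref{classical} and of Corollary \ref{zero}. Section 5 treats the closed formulas and the example.

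\section{Proof of Theorem \ref{sets}}
Assume \eqref{H1} and \eqref{H2}. Fix $q\ge2$ with $q\rho\ge2$ and put
$$\kappa(t)=t\int\min\big(1,\|y\|^q/b(t)^q\big)\Pi(dy)+\min(t,1/t),\qquad Y^{(t)}_s=X^{(t)}_s-\E X^{(t)}_s .$$
A L\'evy process with bounded jumps has all moments, also in Banach space \cite{dA}. Note that $X=X^{(t)}$ on $[0,t]$ outside an event of probability at most $\kappa(t)$.

\begin{lem}\label{prep}
\begin{itemize}
\item[(a)] $\int_\T\kappa(t)\,dt/t<\infty$, and $\kappa(t)\to0$ as $t\to t_*$.
\item[(b)] For each $\epsilon>0$ there is an $M$ with $\PP\{\sup_{u\le s}\|X_u\|>Mb(s)\}\le\epsilon$ for all $s\in\T$.
\item[(c)] There is a $C$ such that eventually, for all $s\in\T$ with $s\le t$,
$$\E\|Y_s^{(t)}\|^q\le Cb(t)^q\big((s/t)^{q\rho}+(s/t)\kappa(t)\big).$$
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $N(y)=\int_\T I\{b(t)<\|y\|\}dt$, so that $\int N\,d\Pi<\infty$ by \eqref{H1}. By \eqref{b1} and $q\rho>1$, the integral $\int_\T\min(1,\|y\|^q/b(t)^q)dt$ is at most a constant times $N(y)$ in case (I), and times $N(y)+1$ in case (II). This gives the first claim. The second follows since $\kappa(s)\ge\kappa(t)/2$ for $t/2\le s\le t$.

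(b) By \eqref{H2} the family $X_s/b(s)$, $s\in\T$, is bounded in probability. Apply Etemadi's inequality $\PP\{\sup_{u\le s}\|X_u\|>3x\}\le3\sup_{u\le s}\PP\{\|X_u\|>x\}$.

(c) Hoffmann-J\o rgensen's inequality \cite[Proposition 6.8]{LT} says that independent symmetric vectors $\zeta_i$ with $\PP\{\|\sum\zeta_i\|>x\}\le(8\cdot3^q)^{-1}$ satisfy
$$\E\Big\|\sum\zeta_i\Big\|^q\le2\cdot3^q\big(x^q+\E\max_i\|\zeta_i\|^q\big).$$
Apply it to the increments on $[0,s]$ of $X^{(t)}$ minus an independent copy. By (a) and (b) we can eventually take $x=2Mb(s)$ with a fixed $M$. In case (I) let the mesh tend to zero. By dominated convergence the largest increment may then be replaced by the largest jump. In both cases the last expectation is thereby bounded by $2^qs\int_{\|y\|\le b(t)}\|y\|^q\Pi(dy)$. Jensen's inequality removes the symmetrization, and \eqref{b1} gives (c).
\end{proof}

\subsection{An inequality for sums}
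Let $\xi_1,\dots,\xi_n$ be i.i.d.\ mean zero vectors in $B$ with law $\mu$ and $n\E\|\xi_1\|^q\le\kappa\le1/e$. Put $W_k=\xi_1+\dots+\xi_k$, $W=W_n$ and
$$|x|=\sup\{f(x):\E f(\xi_1)^2\le1\}.$$
If $x=\int yg(y)\mu(dy)$, then $|x|\le\|g\|_{L^2(\mu)}$. Conversely, by the Riesz theorem every $x$ with $|x|<\infty$ has such a representation with equality, where $g$ lies in the closure of $B^*$ and depends measurably on $x$.

Let $(\mathcal G_i)$ be a filtration such that $\xi_i$ is $\mathcal G_i$-measurable and independent of $\mathcal G_{i-1}$. A \emph{strategy} is a sequence of $\mathcal G_{i-1}$-measurable vectors $h_i$, $1\le i\le n$. Its total shift is $h=\sum h_i$ and its energy is $\frac12\sum|h_i|^2$.

\begin{theo}\label{MD}
Let $0<\delta\le1/4$, $0<\epsilon\le1$, let $A$ be a Borel set and put
$$\Delta=8\,\E\|W_{\lceil\delta n\rceil}\|+6\delta^{-1}\kappa^{1/(2q)}\log(1/\kappa).$$
\begin{itemize}
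\item[(a)] If $p=\PP\{W\in A\}\ge4\kappa\epsilon^{-q}$, there is a strategy for the natural filtration, of energy at most $(1+5\delta)\big(\log(2/p)+\delta^{-1}\log(1/\delta)\big)$, such that
$$\PP\{\dist(W+h,A)<2\epsilon\}\ge1-\delta-\Delta/\epsilon.$$
\item[(b)] Every strategy of energy at most $r\le\log(1/\kappa)$ satisfies
$$\PP\{\dist(W,A)<\epsilon\}\ge\big(\PP\{W+h\in A\}-\Delta/\epsilon\big)_+^{1+1/\delta}\,e^{-(1+3\delta)r}.$$
\end{itemize}
\end{theo}

Martingale transforms are unbounded in a general Banach space. The following lemma controls the particular martingales that we need.

\begin{lem}\label{thin}
Let events $C_i$ and vectors $\zeta_i$ be adapted to a filtration $(\mathcal H_i)$. Suppose that the measures $\lambda_i=\PP(C_i,\zeta_i\in\cdot\,|\mathcal H_{i-1})$ satisfy $\lambda_i\le\delta\mu$, and let $m_i=\int y\,\lambda_i(dy)$. Then
$$\E\Big\|\sum_{i=1}^n(\zeta_iI_{C_i}-m_i)\Big\|\le4\,\E\|W_{\lceil\delta n\rceil}\|.$$
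\end{lem}

\begin{proof}
With $p_i=\lambda_i(B)$ we have $\zeta_iI_{C_i}-m_i=\alpha_i-\alpha_i'$, where
$$\alpha_i=\zeta_iI_{C_i}-\frac{m_i}{1-p_i}I_{C_i^c},\qquad\alpha_i'=\frac{m_i}{1-p_i}(I_{C_i}-p_i).$$
Let $\nu$ be the law of a vector which equals $\xi_1$ with probability $\delta$ and $0$ otherwise. The measure $\nu-\lambda_i$ is nonnegative, has mass $1-p_i$ and first moment $-m_i$. Jensen's inequality therefore gives, for convex Lipschitz $G$,
$$\E(G(\alpha_i)|\mathcal H_{i-1})=\int G\,d\lambda_i+(1-p_i)G\Big(\frac{-m_i}{1-p_i}\Big)\le\int G\,d\nu.$$
Moreover $\E(\alpha_i|\mathcal H_{i-1})=0$ and $\alpha_i'=p_i\E(\alpha_i|\mathcal H_{i-1},I_{C_i})$. By Jensen's inequality again, the same bound holds for $\alpha_i'$.

Now replace the summands one at a time by independent vectors of law $\nu$, starting with the last. This shows that $\E\|\sum\alpha_i\|$ and $\E\|\sum\alpha_i'\|$ are at most $\E\|W_N\|$, where $N$ is an independent binomial$(n,\delta)$ variable. Since $\E\|W_k\|$ is non-decreasing and subadditive in $k$, we have $\E\|W_k\|\le(1+k/\lceil\delta n\rceil)\E\|W_{\lceil\delta n\rceil}\|$. Hence $\E\|W_N\|\le2\E\|W_{\lceil\delta n\rceil}\|$.
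\end{proof}

Put $w=\kappa^{1/(2q)}$ and $J(x)=\sum_i\|x_i\|I\{\|x_i\|>w\}$ for $x\in B^n$. By Markov's inequality,
\begin{equation}\label{J}
\E J(\xi)\le w,\qquad n\E\|\xi_1\|^2I\{\|\xi_1\|>w\}\le w^2,\qquad\PP\{J(\xi)>\epsilon\}\le2\kappa\epsilon^{-q}.
\end{equation}
For the last bound note that either one summand exceeds $\epsilon$ or two exceed $w$, and that $n\PP\{\|\xi_1\|>w\}\le\sqrt\kappa$.

Both parts of Theorem \ref{MD} use the following coupling. Add independent uniform variables $U_i,U_i'$ to the space and let $\mathcal H_i=\mathcal G_i\vee\sigma(U_j,U_j':j\le i)$. Suppose that at step $i$ we are given an $\mathcal H_{i-1}$-measurable probability density $\phi_i$ with respect to $\mu$. Let $D_i=\{U_i>\phi_i(\xi_i)\}$. Off $D_i$ put $\eta_i=\xi_i$. On $D_i$ use $U_i'$ to draw $\eta_i$ from the law proportional to $(\phi_i-1)^+\mu$. Given $\mathcal H_{i-1}$, the vector $\eta_i$ has law $\phi_i\mu$, and
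$$\PP(D_i,\xi_i\in\cdot\,|\mathcal H_{i-1})=(1-\phi_i)^+\mu,\qquad\PP(D_i,\eta_i\in\cdot\,|\mathcal H_{i-1})=(\phi_i-1)^+\mu.$$
Set
$$N_i=\{y:|\phi_i(y)-1|\le\delta\},\qquad k_i=\int_{N_i}y\,(\phi_i(y)-1)\mu(dy).$$
Apply Lemma \ref{thin} to $\eta_i$ on $D_i\cap\{\eta_i\in N_i\}$, and to $\xi_i$ on $D_i\cap\{\xi_i\in N_i\}$. We obtain
\begin{equation}\label{couple}
\Big\|\sum\eta_i-W-\sum k_i\Big\|\le M+wF+J(\xi)+J(\eta),\qquad\E M\le8\,\E\|W_{\lceil\delta n\rceil}\|.
\end{equation}
Here $M$ is the sum of the norms of the two martingales, and
$$F=\sum I_{D_i}\big(I\{\eta_i\notin N_i\}+I\{\xi_i\notin N_i\}\big),\qquad\E F=\E\sum\int_{N_i^c}|\phi_i-1|\,d\mu.$$
If $N_i=B$ for all $i$, the left-hand side of \eqref{couple} is at most $M$.

\subsection{The upper bound part}
We prove Theorem \ref{MD}(a), with $(\mathcal G_i)$ the natural filtration. Let
$$A'=\Big\{x\in B^n:\sum x_i\in A,\ J(x)\le\epsilon\Big\},\qquad\mu^n(A')=e^{-u}.$$
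By \eqref{J}, $u\le\log(2/p)\le\log(1/\kappa)$. Let $P_i(x_1,\dots,x_i)$ be the $\mu^{n-i}$-measure of the corresponding section of $A'$. Run the coupling with
$$\phi_i(y)=P_i(\eta_1,\dots,\eta_{i-1},y)/P_{i-1}(\eta_1,\dots,\eta_{i-1}).$$
Then almost surely $\eta\in A'$ and $\prod\phi_i(\eta_i)=e^u$.

The function $\chi(s)=(1-\delta)s+\delta-s^{1-\delta}$ is convex, $\chi(1)=\chi'(1)=0$, and $\chi''\ge\delta/(1+5\delta)$ on $]0,1+\delta]$. Hence
\begin{equation}\label{chi}
\chi(s)\ge\frac{\delta(s-1)^2}{2(1+5\delta)}\ \text{ if }|s-1|\le\delta,\qquad\chi(s)\ge\frac{\delta^2|s-1|}5\ \text{ otherwise}.
\end{equation}
Let $H_i=\int\chi(\phi_i)d\mu$ and $H=\sum H_i$. As
$$\E(\phi_i(\eta_i)^{-\delta}|\mathcal H_{i-1})=\int\phi_i^{1-\delta}d\mu=1-H_i\le e^{-H_i},$$
the products $\prod_{j\le i}\phi_j(\eta_j)^{-\delta}e^{H_j}$ form a supermartingale. Thus $\E e^H\le e^{\delta u}$, and in particular
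$$\E H\le\delta u,\qquad\PP\{H>\delta u+\log(1/\delta)\}\le\delta.$$
By \eqref{chi}, $\E F\le5u/\delta$ and $\frac12\sum|k_i|^2\le(1+5\delta)H/\delta$.

Let $r=(1+5\delta)(u+\delta^{-1}\log(1/\delta))$ and $h_i=k_iI\{\frac12\sum_{j\le i}|k_j|^2\le r\}$. This strategy has energy at most $r$, and $h=\sum k_i$ with probability at least $1-\delta$. We have $\sum\eta_i\in A$, $J(\eta)\le\epsilon$ and $\E(M+wF+J(\xi))\le\Delta$. So \eqref{couple} and Markov's inequality give the required probability bound.

Finally, $h_i$ is a Borel function of $\xi_j,U_j,U_j'$, $j<i$, and the energy bound holds identically. By Fubini's theorem we can fix the values of all $U_j,U_j'$ without decreasing the probability. This gives a strategy for the natural filtration.

\subsection{The lower bound part}
We prove Theorem \ref{MD}(b). Write $h_i=\int yg_i(y)\mu(dy)$, where $g_i$ is $\mathcal G_{i-1}$-measurable and $\int g_i^2d\mu=|h_i|^2$. Run the coupling with
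$$\phi_i=1+g_iI\{|g_i|\le\delta/2\}-\int g_iI\{|g_i|\le\delta/2\}d\mu.$$
Then $N_i=B$ and $\int(\phi_i-1)^2d\mu\le|h_i|^2$. Since $\mu$ has mean zero, $h_i-k_i=\int yg_iI\{|g_i|>\delta/2\}d\mu$. Splitting this integral at $\|y\|=w$ and using \eqref{J}, we get
$$\sum\|h_i-k_i\|\le\sum\Big(\frac{2w}\delta|h_i|^2+\frac w{\sqrt n}|h_i|\Big)\le\frac{4wr}\delta+w\sqrt{2r}\le\frac{6w}\delta\log(1/\kappa).$$
Hence $\E\|\sum\eta_i-W-h\|\le\Delta$, and the event $D=\{\dist(\sum\eta_i,A)<\epsilon\}$ satisfies
\begin{equation}\label{D}
\PP(D)\ge\PP\{W+h\in A\}-\Delta/\epsilon.
\end{equation}

Let $Q=\prod\phi_i(\eta_i)$. Integrating out $\eta_n,\dots,\eta_1$ in this order shows that
$$\E(I_DQ^{-1})=\PP\{\dist(W,A)<\epsilon\}.$$
By Taylor's formula,
$$\E(\phi_i(\eta_i)^\delta|\mathcal H_{i-1})=\int\phi_i^{1+\delta}d\mu\le1+\frac{\delta(1+\delta)}{2(1-\delta)}|h_i|^2\le e^{\delta(1+3\delta)|h_i|^2/2}.$$
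The supermartingale argument used before now yields $\E Q^\delta\le e^{\delta(1+3\delta)r}$. H\"older's inequality gives
$$\PP(D)\le\big(\E I_DQ^{-1}\big)^{\delta/(1+\delta)}\big(\E Q^\delta\big)^{1/(1+\delta)}.$$
Together with \eqref{D} this proves (b). \qed

\subsection{From sums to the process}
\begin{lem}\label{two}
Given $0<\epsilon\le1$, there is a $C$ such that eventually, for all Borel sets $A$,
\begin{align}
\PP\{X_t/b(t)\in A\}&\le C\big(e^{-R_t(A^\epsilon)}+\kappa(t)\big),\label{up}\\
e^{-R_t(A)}&\le C\big(\PP\{X_t/b(t)\in A^\epsilon\}+\kappa(t)\big).\label{low}
\end{align}
\end{lem}

\begin{proof}
In case (II) take $n=t$. In case (I) let $n$ be any integer with $n\ge1/\kappa(t)$. Put
$$\xi_i=\big(Y^{(t)}_{it/n}-Y^{(t)}_{(i-1)t/n}\big)/b(t),\qquad\mathcal G_i=\mathcal F_{it/n},\qquad c_t=\E X_t^{(t)}/b(t).$$
Then $X_t/b(t)=W+c_t$ outside an event of probability at most $\kappa(t)$. Also $|x/b(t)|^2=(n/t)|x|_t^2$. So division by $b(t)$ turns a control on the grid $\{it/n\}$ into a strategy with the same energy, and conversely. Any control can be spread evenly over a suitable such grid without changing its shift or its energy.

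Lemma \ref{prep}(c) shows that $n\E\|\xi_1\|^q\le\kappa:=C_0\kappa(t)$. It also shows that for fixed $\delta$ we have $\Delta\le C_1\delta^\rho+o(1)$ as $t\to t_*$, uniformly in $n$. Here $C_0$ and $C_1$ do not depend on $\delta$.

Let $\eta=\epsilon/5$ and $\gamma=\min(\beta,1-\beta)/4$. Choose $M\ge1$ with $\PP\{\|X_t\|>Mb(t)\}\le\gamma$ for $t\in\T$. Then choose $\delta\le\gamma$ so small that $5\delta M<\eta$ and eventually $\Delta\le\eta\gamma$. Eventually also $\kappa(t)\le\gamma$ and $\kappa\le1/e$.

Multiplying a control by $\vartheta=(1+5\delta)^{-1/2}$ divides its energy by $1+5\delta$. On $\{\|X_t\|\le Mb(t)\}$ it moves the point $x=(X_t+h)/b(t)$ by at most $5\delta(\|x\|+M)$. Therefore, for every Borel set $E$,
\begin{equation}\label{shrink}
\PP\{(X_t+\vartheta h)/b(t)\in E^\eta\}\ge\PP\{(X_t+h)/b(t)\in E\}-\gamma.
\end{equation}

To prove \eqref{up}, let $p=\PP\{W\in A-c_t\}\ge\PP\{X_t/b(t)\in A\}-\kappa(t)$. We may assume that $p\ge4\kappa\eta^{-q}$. Theorem \ref{MD}(a), with $\eta$ in place of $\epsilon$, gives a control of energy at most $(1+5\delta)(\log(1/p)+C_2)$ with
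$$\PP\{(X_t+h)/b(t)\in A^{2\eta}\}\ge1-3\gamma.$$
Since $(A^{2\eta})^\eta\subset A^\epsilon$ and $1-4\gamma\ge\beta$, \eqref{shrink} gives $R_t(A^\epsilon)\le\log(1/p)+C_2$.

To prove \eqref{low}, we may assume that $r:=R_t(A)+1\le\log(1/\kappa)$. Take a control of energy at most $r$ with $\PP\{(X_t+h)/b(t)\in A\}\ge\beta$. By \eqref{shrink},
$$\PP\{W+\vartheta h/b(t)\in A^\eta-c_t\}\ge\beta-2\gamma.$$
Theorem \ref{MD}(b) now gives
$$\PP\{\dist(W+c_t,A^\eta)<\eta\}\ge(\beta/4)^{1+1/\delta}e^{-r}.$$
The left-hand side is at most $\PP\{X_t/b(t)\in A^\epsilon\}+\kappa(t)$.
\end{proof}

It remains to pass from probabilities to paths. The next lemma is Kesten's clustering criterion \cite{Ke}, in the form given in \cite[Theorem 5.1]{E}, with a set in place of a point.

\begin{lem}\label{BC}
Let $A$ be a Borel set and $0<\eta\le1/2$.
\begin{itemize}
\item[(a)] If $\int_\T\PP\{X_t/b(t)\in A^{3\eta}\}dt/t<\infty$, then almost surely $X_t/b(t)\notin A^\eta$ eventually.
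\item[(b)] If $\int_\T\PP\{X_t/b(t)\in A\}dt/t=\infty$, then almost surely $X_t/b(t)\in A^\eta$ i.o.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{b1}, \eqref{b2} and Lemma \ref{prep}(b) there is a $\delta>0$ such that for $s$ close to $t_*$,
\begin{equation}\label{small}
b(s)\ge(1-\eta)b(s+\delta s),\qquad\PP\Big\{\sup_{u\le\delta s}\|X_u\|\ge\eta b(s)\Big\}\le\eta.
\end{equation}

(a) Let $a^2=1+\delta$ and $I_k=[a^k,a^{k+1}[\,\cap\,\T$. Fix a finite subset of $I_k$ and stop at its first point $s$ with $X_s/b(s)\in A^\eta$. By \eqref{small} and the Markov property, with conditional probability at least $1/2$ we then have $X_t/b(t)\in(A^\eta)^\eta\subset A^{3\eta}$ for all $t\in I_{k+1}$. As $A^\eta$ is open and the paths are right-continuous, it follows that
$$\PP\{X_s/b(s)\in A^\eta\text{ for some }s\in I_k\}\le2\inf_{t\in I_{k+1}}\PP\{X_t/b(t)\in A^{3\eta}\}.$$
The right-hand side is summable as $a^k\to t_*$, and the Borel--Cantelli lemma applies.

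(b) In each dyadic block pick a time at which $\PP\{X_t/b(t)\in A\}$ is at least half its supremum over the block. Keeping a suitable arithmetic progression of blocks, we get times $t_k\to t_*$, with mutual ratios at least $1+1/\delta$, such that the sum of these probabilities diverges. Let $s_k=\sum_{j:\,t_j<t_k}t_j\le\delta t_k$ and
$$E_k=\{(X_{s_k+t_k}-X_{s_k})/b(t_k)\in A\},\qquad E_k'=\{\|X_{s_k}\|<\eta b(t_k)\}.$$
The $E_k$ are independent, so infinitely many occur almost surely. The event $E_k'$ has probability at least $1-\eta$ and is independent of the family $\{E_j:t_j\ge t_k\}$. Decomposing a finite union of the $E_k$ according to the largest $t_k$ for which $E_k$ occurs, we find
$$\PP\Big(\bigcup(E_k\cap E_k')\Big)\ge(1-\eta)\,\PP\Big(\bigcup E_k\Big).$$
So $E_k\cap E_k'$ occurs for infinitely many $k$ with probability at least $1-\eta$. On this event $X_t/b(t)\in A^\eta$ for $t=s_k+t_k$, by \eqref{small}. The same holds for every smaller $\eta$, so the probability is one.
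\end{proof}

By Lemmas \ref{prep}(a) and \ref{two}, condition \eqref{test} is equivalent to
$$\int_\T\PP\{X_t/b(t)\in A^\epsilon\}\frac{dt}t=\infty\quad\text{for all }\epsilon>0.$$
Theorem \ref{sets} now follows from Lemma \ref{BC}. \qed

\section{Proofs of Theorems \ref{main}, \ref{classical} and Corollary \ref{zero}}
\noindent\emph{Proof of Theorem \ref{main}.}
The upper limit is almost surely constant by the zero-one laws of Blumenthal and Kolmogorov. If it is finite, \eqref{H2} holds. If \eqref{H1} fails, then \eqref{b1} gives $\int_\T\overline\Pi(Cb(t))dt=\infty$ for every $C$. Jumps of norm greater than $Cb(t)$ then occur i.o., and the upper limit is infinite.

Now assume both conditions and let $A_\lambda=\{x:\|x\|\ge\lambda\}$. For $\epsilon<1$ we have
$$A_\lambda\subset A_\lambda^\epsilon\subset A_{(1-\epsilon)\lambda-\epsilon}.$$
If the integral in the theorem diverges at $\lambda$, then \eqref{test} holds for $A_\lambda$, and the upper limit is at least $\lambda$. If it converges at some $\lambda'<\lambda$, then \eqref{test} fails for $A_\lambda$, and the upper limit is at most $\lambda$. \qed

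\medskip
\noindent\emph{Proof of Corollary \ref{zero}.}
Let $I_t(A)=b^2(t)\inf_{x\in A}|x|_t^2/(2t)$. Eventually $\PP\{\|X_t\|<\epsilon b(t)\}>\max(\beta,1-\beta)$. The one-step controls $h=b(t)x$, $x\in A$, then show that $R_t(A^\epsilon)\le I_t(A)$. By \eqref{CS} we also have $I_t(A^\epsilon)\le R_t(A)$. Finally, $I_t(A_\lambda)=\lambda^2b^2(t)/(2t\sigma_t^2)$. \qed

\medskip
From now on we assume \eqref{BLIL} and take $b(t)=\sqrt{2tLLt}$ in case (II). Then \eqref{H1} and \eqref{H2} hold. Since $\Sigma_n(f)\le\|f\|_2^2$, we have $K_n\subset K$ and $\sigma_n\le\sigma$. Write $Y_n=Y_n^{(n)}$ and $\gamma_n=\E\|S_n\|/a_n$.

\begin{lem}\label{conc}
The sequence $\|S_n\|/a_n$ is uniformly integrable. Moreover,
$$\E|G(S_n/a_n)-\E G(S_n/a_n)|\to0$$
uniformly over all $1$-Lipschitz functions $G$ on $B$.
\end{lem}

\begin{proof}
The first condition in \eqref{BLIL} and dominated convergence give, for $1\le p<2$,
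\begin{equation}\label{trunc}
n\E\|Z\|^pI\{\|Z\|>a_n\}=o(a_n^p),\qquad n\E\|Z\|^2I\{\|Z\|\le a_n\}=o(a_n^2).
\end{equation}
As $\E Z=0$, the first relation implies $\E\|S_n-Y_n\|=o(a_n)$. By Lemma \ref{prep}(c), $Y_n/a_n$ is bounded in $L^q$, which gives uniform integrability. By the Efron--Stein inequality and the second relation, $\operatorname{Var}G(Y_n/a_n)\to0$ uniformly in $G$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{classical}.}
By \eqref{CS}, a control of energy at most $\theta LLn$ has $h\in\sqrt\theta a_nK_n$, and so $\|h\|\le\sqrt\theta\sigma a_n$. Rescaling controls, we see that
\begin{equation}\label{lip}
0\le v_n(\theta)-v_n(\theta')\le\sigma\sqrt{\theta-\theta'},\qquad0\le\theta'\le\theta.
\end{equation}

Let $0<\lambda'<\lambda<\Lim_\theta v_n(\theta)$. By uniform integrability there is a $\beta\in\,]0,1[$ such that, for controls of energy at most $\theta LLn$,
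$$\E\|S_n+h\|>\lambda a_n\quad\text{implies}\quad\PP\{\|S_n+h\|\ge\lambda'a_n\}\ge\beta.$$
With this $\beta$ we have $R_n(\lambda')\le\theta LLn$ whenever $v_n(\theta)>\lambda$. Hence $\sum e^{-R_n(\lambda')}/n=\infty$, and $\Lambda\ge\lambda'$ by Theorem \ref{main}.

Conversely, let $0\le\lambda<\Lambda$, $\beta\in\,]0,1[$ and $\epsilon=1/k$ with $k$ a positive integer. By Theorem \ref{main}, $\sum e^{-R_n(\lambda)}/n=\infty$. The terms with $R_n(\lambda)\ge(1+\epsilon)LLn$ have a finite sum. So for some $\theta\in\{0,\epsilon,\dots,1\}$ the series $\sum n^{-1}(Ln)^{-\theta}$ diverges over the set of $n$ with
$$\theta LLn\le R_n(\lambda)<(\theta+\epsilon)LLn.$$
For these $n$ we have $v_n(\theta+\epsilon)\ge\beta\lambda$. With $\theta'=(\theta-\epsilon)^+<1$, \eqref{lip} gives
$$\Lim_{\theta'}v_n(\theta')\ge\beta\lambda-\sigma\sqrt{2\epsilon}.$$
Letting $k\to\infty$ and $\beta\uparrow1$ proves the formula.

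For the last claim let $n\ge m$ and spread a given control evenly over unit steps. Divide $[0,n]$ into $m$ blocks of non-decreasing integer lengths, each at most $2n/m$. The total shift made in a block is known at its end. We can therefore apply it in the next block instead, and by the Cauchy--Schwarz inequality this costs no more energy. Only the shift of the last block is lost, and its norm is at most $\sigma a_n\sqrt{2\theta/m}$. \qed

\section{Closed formulas}
\subsection{Proof of Theorem \ref{compact}}
The support function $\Sigma_n^{1/2}$ of $K_n\subset K$ converges pointwise to $\|\cdot\|_2$. Hence $\|f\|_2=\max_{x\in K}f(x)$. Weak$^*$ convergence in $B_1^*$ is uniform on the compact set $K$, so $B_1^*$ is compact for the pseudometric given by $\|\cdot\|_2$. The seminorms $\Sigma_n^{1/2}$ are dominated by $\|\cdot\|_2$ and therefore converge uniformly on $B_1^*$. This means that $K_n\to K$ in Hausdorff distance.

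Fix $\theta\in[0,1[$ and put
$$u_n=\sup_{x\in K}\E\|S_n/a_n+\sqrt\theta x\|,\qquad c=\sup_{f\in B_1^*}\{\sqrt\theta\|f\|_2+\Gamma_\theta(f)\}.$$
By Theorem \ref{classical} it suffices to prove
$$c\le\Lim_\theta u_n\le\Lim_\theta v_n(\theta)\le c.$$
The middle inequality holds because the one-step controls $h=\sqrt\theta a_nx$, $x\in K_n$, have energy at most $\theta LLn$, and $K_n\to K$.

Write $G_{f,\epsilon}(y)=\sup_{g\in U(f,\epsilon)}g(y)$. Given $f$, choose $x\in K$ with $f(x)=\|f\|_2$. Then
$$\|y+\sqrt\theta x\|\ge G_{f,\epsilon}(y)+\sqrt\theta\|f\|_2-\epsilon\quad\text{for all }y\in B,$$
which gives the first inequality.

For the last one fix $\eta>0$. For each $f$ choose $\epsilon(f)\le\eta$ such that $\Lim_\theta\E G_{f,\epsilon(f)}(S_n/a_n)\le\Gamma_\theta(f)+\eta$. Finitely many of the sets $U(f_i,\epsilon(f_i))$ cover $B_1^*$. Every control admitted in $v_n(\theta)$ has $h\in\sqrt\theta a_nK$, so
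$$\|S_n+h\|/a_n\le\max_i\big\{G_{f_i,\epsilon(f_i)}(S_n/a_n)+\sqrt\theta\|f_i\|_2\big\}+\eta.$$
By Lemma \ref{conc}, the expectation of this maximum exceeds the maximum of the expectations by $o(1)$. Thus $\Lim_\theta v_n(\theta)\le c+2\eta$. \qed

\subsection{Proof of Corollary \ref{lp}}
By Pitt's theorem every bounded operator from a Hilbert space into $\ell_p$, $p<2$, is compact. So $K$ is compact. Each coordinate of $S_n/a_n$ tends to zero in probability. Together with Lemma \ref{conc} this shows, for finitely supported $x$, that
$$\E\|S_n/a_n+x\|-(\gamma_n^p+\|x\|^p)^{1/p}\to0.$$
Both terms are $1$-Lipschitz in $x$, so the convergence is uniform on compact sets. Since $\sup_{x\in K}\|x\|=\sigma$, the first formula follows from Theorem \ref{compact}.

Now let $Z=(Z^{(j)})$ be symmetric. We have to show that $\Gamma_\theta\ge\Gamma$ for $\theta<1$. Let $N_t$ be an independent Poisson process of rate one and $\psi_j(s)=\E(1-\cos sZ^{(j)})$. With a constant $c_p>0$,
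$$\Phi(t):=\E\|S_{N_t}\|^p=c_p\sum_j\int_0^\infty\big(1-e^{-t\psi_j(s)}\big)s^{-1-p}ds.$$
By symmetry and \eqref{trunc},
$$\E\|S_n-Y_n\|^p\le n\E\|Z\|^pI\{\|Z\|>a_n\}=o(a_n^p).$$
Further, $\operatorname{Var}\|Y_n\|=o(a_n^2)$ and $\E\|S_{N_n}-S_n\|^p\le n^{p/2}\E\|Z\|^p$. Consequently
$$\Phi(n)^{1/p}/a_n-\gamma_n\to0.$$

For integers $k\ge1$ we have $\psi_j(ks)\le k^2\psi_j(s)$, and a change of variables gives $\Phi(k^2t)\ge k^p\Phi(t)$. As $\Phi$ is non-decreasing, it follows that
$$\gamma_{n'}\ge\frac{1-\epsilon}{\sqrt{1+\epsilon}}\,\gamma_n-o(1)\qquad\text{if }n'\ge n/\epsilon^2\text{ and }LLn'\le(1+\epsilon)LLn.$$
The sum of $1/(n'(Ln')^\theta)$ over this range tends to infinity with $n$. Taking a sequence of $n$ along which $\gamma_n\to\Gamma$, and then letting $\epsilon\downarrow0$, we obtain $\Gamma_\theta\ge\Gamma$. \qed

\subsection{Proof of Example \ref{ex}}
Let $u_k=4^{k^2}$ and $x_k=\exp(e^{u_k})$. Split the index set of $c_0$ into blocks $I_k$, $k\ge1$, of size $d_k=\lceil e^{u_k}\rceil$. With probability $x_k^{-2}$ let $Z=x_k\sum_{j\in I_k}\pm e_j$, with independent fair signs, and call this a step of type $k$. With the remaining probability let $Z=0$.

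The coordinates of $Z$ are orthonormal in $L^2$. So $K$ is the unit ball of $\ell_2$, $\sigma=1$, and $|e_j|_n=1$ if $j\in I_k$ and $x_k\le a_n$. Also $\E\|Z\|^2/LL\|Z\|=\sum1/u_k<\infty$.

Given that $m$ steps of type $k$ have occurred, the coordinates in $I_k$ are independent simple random walks of length $m$, multiplied by $x_k$. The expectation of their largest modulus is at most $x_k\sqrt{2m\log(2d_k)}$. By Jensen's inequality and \eqref{trunc},
$$\E\|S_n\|\le\sum_{k:\,x_k\le a_n}\sqrt{2n\log(2d_k)}+o(a_n)\le(1+o(1))a_n,$$
since the last term of the sum dominates and has $u_k\le LLn$. Thus \eqref{BLIL} holds and $\Gamma\le1$.

A vector $x\in K$ has at most $\epsilon^{-2}$ coordinates of modulus greater than $\epsilon$. Each coordinate of $S_n/a_n$ has $L^2$-norm $(2LLn)^{-1/2}$. Using Lemma \ref{conc} we get
$$\sup_{x\in K}\E\|S_n/a_n+x\|\le1+\epsilon+o(1),$$
which is the first claim.

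Next fix $\theta<1$ and consider the $n$ with $(1+\epsilon)u_k\le LLn\le(1+2\epsilon)u_k$, where $k\to\infty$. The sum of $1/(n(Ln)^\theta)$ over these $n$ diverges. By time $\lfloor n/2\rfloor$ the number of steps of type $k$ is $(1+o(1))n/(2x_k^2)$ in probability, which exceeds every power of $\log d_k$. By the normal approximation for moderate deviations of the binomial law, the largest coordinate of $S_{\lfloor n/2\rfloor}$ in $I_k$ is therefore $(1+o(1))\sqrt{nu_k}$ in probability.

Let $j$ be the index of that coordinate. Make no shift up to time $\lfloor n/2\rfloor$, and then use the shift $\sqrt{\theta nLLn}\,e_j$. This control has energy at most $\theta LLn$. The later steps change coordinate $j$ by $O(\sqrt n)$ in probability, so
$$v_n(\theta)\ge\frac1{\sqrt{2(1+2\epsilon)}}+\sqrt{\theta/2}-o(1).$$
Letting $\epsilon\downarrow0$ and $\theta\uparrow1$ in Theorem \ref{classical} gives $\Lambda\ge\sqrt2$. \qed

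\begin{thebibliography}{99}
\bibitem{dA} A. de Acosta, Exponential moments of vector valued random series and triangular arrays. \emph{Ann. Probab.} \textbf{8} (1980), 381--389.
\bibitem{AKL} A. de Acosta, J. Kuelbs and M. Ledoux, An inequality for the law of the iterated logarithm. In \emph{Probability in Banach Spaces IV}, Lecture Notes in Math. \textbf{990}, Springer, 1983, 1--29.
\bibitem{Al} K. S. Alexander, Characterization of the cluster set of the LIL sequence in Banach space. \emph{Ann. Probab.} \textbf{17} (1989), 737--759.
\bibitem{BDM} J. Bertoin, R. A. Doney and R. A. Maller, Passage of L\'evy processes across power law boundaries at small times. \emph{Ann. Probab.} \textbf{36} (2008), 160--197.
\bibitem{BD} M. Bou\'e and P. Dupuis, A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} \textbf{26} (1998), 1641--1659.
\bibitem{BDG} A. Budhiraja, P. Dupuis and A. Ganguly, Moderate deviation principles for stochastic differential equations with jumps. \emph{Ann. Probab.} \textbf{44} (2016), 1723--1775.
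\bibitem{E} U. Einmahl, LIL type behavior of multivariate L\'evy processes at zero. arXiv:1806.07184 (2018).
\bibitem{EL} U. Einmahl and D. Li, Characterization of LIL behavior in Banach space. \emph{Trans. Amer. Math. Soc.} \textbf{360} (2008), 6677--6693.
\bibitem{Ke} H. Kesten, The limit points of a normalized random walk. \emph{Ann. Math. Statist.} \textbf{41} (1970), 1173--1205.
\bibitem{Le} M. Ledoux, Sur les d\'eviations mod\'er\'ees des sommes de variables al\'eatoires vectorielles ind\'ependantes de m\^eme loi. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{28} (1992), 267--280.
\bibitem{LT88} M. Ledoux and M. Talagrand, Characterization of the law of the iterated logarithm in Banach spaces. \emph{Ann. Probab.} \textbf{16} (1988), 1242--1264.
\bibitem{LT90} M. Ledoux and M. Talagrand, Some applications of isoperimetric methods to strong limit theorems for sums of independent random variables. \emph{Ann. Probab.} \textbf{18} (1990), 754--789.
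\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{Leh} J. Lehec, Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{49} (2013), 885--899.
\bibitem{Ma} K. Marton, Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. \emph{Ann. Probab.} \textbf{24} (1996), 857--866.
\bibitem{Sato} K. Sato, \emph{L\'evy Processes and Infinitely Divisible Distributions}. Cambridge University Press, 1999.
\bibitem{Sav} M. Savov, Small time two-sided LIL behavior for L\'evy processes at zero. \emph{Probab. Theory Related Fields} \textbf{144} (2009), 79--98.
\end{thebibliography}
\end{document}
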